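\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tav}{t_{\mathrm{av}}}
\newcommand{\treg}{t_{\mathrm{reg}}}

\begin{document}
\title{Gumbel fluctuations for the cover time in arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

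\begin{abstract}
We determine which sequences of finite vertex-transitive graphs have Gumbel cover time fluctuations, with no assumption on the degree. The criterion is spectral: a Gaussian random walk built from the eigenvalues has to stay below the logarithm. Unless the degree $d$ is very close to the number $n$ of vertices, it reduces to two explicit conditions, $\trel\log n\ll n$ and $\frac{n}{\thit}\log n-\log d\gg\sqrt{\log(n/d)}$. In bounded degree this is the diameter condition of Berestycki, Hermon and Teyssier. The second condition has no counterpart there, and comes from a phase transition of random energy model type. The proof combines a degree-free heat kernel bound, a decomposition of the walk into independent blocks, and a comparison with a Gaussian partition function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Throughout, $\Gamma$ is a finite connected vertex-transitive graph without loops or multiple edges, identified with its vertex set. It has $n$ vertices, degree $d$ and diameter $D$, and $o$ is a fixed vertex. Let $X$ be the continuous-time simple random walk on $\Gamma$ with jump rate one, and let $T_x$ be the hitting time of $x$. The \textbf{cover time} and the maximal hitting time are
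\[
\taucov=\max_xT_x,\qquad \thit=\max_{x,y}\E_xT_y .
\]
We consider sequences of such graphs with $n\to\infty$. If the $T_x$ were independent exponential variables with mean $\thit$, we would have
\begin{equation}\label{G}\tag{G}
\P\big(\taucov\le\thit(\log n+s)\big)\longrightarrow e^{-e^{-s}}\qquad\text{for every }s\in\mathbb R .
\end{equation}
The question is when this prediction is correct.

The first order of the cover time on finite groups was studied by Aldous \cite{Ald83}, and Hermon \cite{Her18} characterised its concentration on all vertex-transitive graphs. Gumbel limits were obtained by Matthews \cite{Mat88,Mat89} for highly symmetric examples such as the hypercube, and by Belius \cite{Bel13} for tori of dimension at least three. Prata \cite{Pra12} gave sufficient conditions for more general graphs, and Hartung and Klippel \cite{HK26} recently treated random regular graphs of fixed degree. On the two-dimensional torus the limit is instead a randomly shifted Gumbel law, as shown by Zhou \cite{Zho26}; see also Dembo, Rosen and Zeitouni \cite{DRZ26} for Brownian motion.

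The closest earlier result is due to Berestycki, Hermon and Teyssier \cite{BHT22}. They proved that, for graphs of \emph{bounded degree}, \eqref{G} is equivalent to the diameter condition $D^2\log n=o(n)$. This is false for general degrees: two cliques joined by a perfect matching have diameter two and do not satisfy \eqref{G}. The purpose of this paper is to remove the assumption on the degree altogether.

\subsection{Main results}
Let $P$ be the transition matrix and $0=\lambda_1<\lambda_2\le\dots\le\lambda_n$ the eigenvalues of $I-P$, so that the relaxation time is $\trel=1/\lambda_2$. Given independent standard Gaussian variables $\xi_i$, set
\[
a_i=\frac{\lambda_i^{-1}}{\sum_{j\ge2}\lambda_j^{-1}}\,\log n,\qquad
S_k=\sum_{i=2}^k\big(a_i+\sqrt{2a_i}\,\xi_i\big).
\]

\begin{thm}\label{T:main}
Let $(\Gamma)$ be any sequence of finite connected vertex-transitive graphs with $n\to\infty$. Then \eqref{G} holds if and only if
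\begin{equation}\label{SC}\tag{SC}
\P\big(S_k\le\log k\ \text{ for all }2\le k\le n/2\big)\longrightarrow1 .
\end{equation}
In that case $\thit\asymp n$, and the number of vertices not visited by time $\thit(\log n+s)$ converges in law to a Poisson variable with mean $e^{-s}$.
\end{thm}

In particular, the validity of \eqref{G} depends only on the spectrum. Except for very dense graphs, the spectral condition \eqref{SC} has a closed form. The next statement applies, for instance, whenever $d\le n^{1-\eps}$.

\begin{thm}\label{T:explicit}
Suppose that $\log(n/d)/(\log\log n)^2\to\infty$. Then \eqref{G} holds if and only if
\[
\text{(i)}\quad\frac{\trel\log n}{n}\longrightarrow0
\qquad\text{and}\qquad
\text{(ii)}\quad\frac{\frac n{\thit}\log n-\log d}{\sqrt{\log(n/d)}}\longrightarrow+\infty .
\]
\end{thm}

We will also prove that $\thit\le C(n+\trel\log n)$ on every vertex-transitive graph, with $C$ absolute (Corollary \ref{C:tail}). This may be compared with the resistance bound of Tessera and Tointon \cite{TT20}, which gives $dD^2$ in place of $\trel$. It shows that (i) implies (ii) when the degree is a small power of $n$.

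\begin{corollary}
There is an absolute constant $c>0$ such that, for graphs with $d\le n^c$, \eqref{G} holds if and only if $\trel\log n=o(n)$.
\end{corollary}

In bounded degree one has $\trel=O(D^2)$, and $\trel$ is of order $D^2$ when $n\le D^3$ \cite[Section 2.3]{BHT22}. So (i) is then the diameter condition, and we recover \cite[Theorem 1.1]{BHT22}. As in that theorem, the normalisation in \eqref{G} is fixed. We do not identify the limit law when \eqref{SC} fails, nor do we extend the total variation results of \cite{BHT22} on the uncovered set.

\subsection{Application to Cayley graphs}
The following Cartesian products show that (i) is not sufficient in general. We write $K_q$ for the complete graph.

\begin{example}[A torus of cliques]
Let $\Gamma=K_q\,\square\,(\Z/\ell\Z)^3$ with $q=n^{\alpha+o(1)}$ and $0<\alpha<1$. Then $\trel\asymp dD^2\asymp n/\ell$, so (i) holds with polynomial room to spare. Summing the inverse eigenvalues gives $\thit/n\to1+\mathcal R$, where $\mathcal R\approx0.2527$ is the effective resistance from the origin to infinity in $\Z^3$. By Theorem \ref{T:explicit}, \eqref{G} holds if $\alpha<1/(1+\mathcal R)\approx0.798$, and fails if $\alpha>1/(1+\mathcal R)$.
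\end{example}

\begin{example}[Rook's graphs]
Let $\Gamma=K_q\,\square\,K_r$ with $2\le r\le\log n$. Here $\lambda_2=\dots=\lambda_r=r/d$, the remaining eigenvalues tend to $1$, and $a_2+\dots+a_r=(1+O(1/r))(\log n)/r$. The deciding constraint in \eqref{SC} is the one at $k=r$, and \eqref{G} holds if and only if
\[
\Big(\log r-\frac{\log n}r\Big)\Big/\sqrt{\log r}\longrightarrow+\infty .
\]
The threshold is thus at $r\sim\log n/\log\log n$, whereas (i) holds as soon as $r\gg\sqrt{\log n}$.
\end{example}

\subsection{Discussion of proof ideas and organisation of the paper}
Near the cover time, the occupation measure of the walk fluctuates along the $i$-th eigenfunction. This multiplies the density of uncovered vertices by a lognormal factor of logarithmic variance $2a_i$. Seen from a typical uncovered vertex, the first $k$ modes multiply the density by $e^{S_k}$ on a region containing roughly $n/k$ vertices. If $S_k$ exceeds $\log k$, the expected number of uncovered vertices is carried by rare events, and the graph is covered earlier than \eqref{G} predicts. This is the mechanism of Derrida's \textbf{random energy model} \cite{Der81}.

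Section \ref{S:prelim} proves a \textbf{heat kernel bound} in terms of $\trel$. As in \cite{BHT22}, the geometric input is the work of Tessera and Tointon, but we apply it to an auxiliary graph defined by the heat kernel. Related constructions appear in \cite{LOG18,Tao17}. We deduce that both \eqref{G} and \eqref{SC} force the walk to regenerate quickly.

Section \ref{S:blocks} cuts the walk into \textbf{independent blocks}. A two-stage argument in the manner of Belius \cite{Bel13} then reduces \eqref{G} to the concentration of the number of uncovered vertices at a slightly earlier time. Section \ref{S:sparse} proves Theorem \ref{T:explicit} by a truncated second moment.

Section \ref{S:dense} treats dense graphs and completes the proof of Theorem \ref{T:main}. It uses Lindeberg's method, in the form popularised by Chatterjee \cite{Cha06}, to pass to a Gaussian partition function. The latter is analysed with the size-biasing and barrier techniques of branching processes and multiplicative chaos \cite{LPP95,Ber17}.

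\section{Preliminaries}\label{S:prelim}

The letters $C,c$ denote positive absolute constants, and $\lesssim$, $\asymp$ hide absolute constants. The symbols $O$ and $o$ may depend on fixed parameters, and $O_\P$, $o_\P$ are their versions in probability. Statements about sequences are meant for $n$ large enough. Inner products and norms refer to the counting measure.

\subsection{The Green function}
Let $\pi$ be the uniform law, $\Pi$ the matrix with all entries $1/n$, $\Delta=I-P$ and $p_t=e^{-t\Delta}$. Fix an orthonormal eigenbasis $(\varphi_i)$ of $\Delta$. By transitivity, every function of $\Delta$ has constant diagonal. The function
\[
p(t)=p_t(o,o)=\frac1n\sum_ie^{-t\lambda_i}
\]
is decreasing and log-convex, and $|p_t(x,y)-1/n|\le p(t)-1/n$. Since $P(x,y)\le1/d$, we also have $p(t)\le e^{-t}+1/d$. Set
\[
G=\int_0^\infty(p_t-\Pi)\,dt,\qquad g=G(o,o),\qquad\rho(x,y)=G(x,y)/g .
\]
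By \cite[Lemmas 2.11 and 2.12]{AF},
\[
\tav:=\E_\pi T_o=ng=\sum_{i\ge2}\lambda_i^{-1},\qquad \E_xT_y=n(g-G(x,y)).
\]
The \emph{regeneration time} is $\treg:=\thit-\tav=-n\min G$. The matrix $G+\treg\Pi$ has nonnegative entries and row sums $\treg$. Together with $|G|\le g$ and $\lambda_i\le2$, this gives $g\ge1/4$ and, for $x\ne y$,
\begin{equation}\label{e:basic}
\trel\le\treg\le\tav,\qquad\sum_z|G(x,z)|\le2\treg,\qquad-\frac{\treg}{\tav}\le\rho(x,y)\le1-\frac1{2g}.
\end{equation}
Splitting the integral defining $G$ at any time $u$, we get
\begin{equation}\label{e:treg}
\treg\le u+\trel\,(np(u)-1).
\end{equation}
Comparing eigenvalues shows that
\begin{equation}\label{e:PGP}
G=I+P-2\Pi+PGP,\qquad\text{so that}\qquad\kappa:=PGP(o,o)=g-1+2/n .
\end{equation}
Finally, we write
\[
\eta=\frac{\log n}{\tav},\quad A_k=\sum_{i=2}^ka_i,\quad A_*=\frac{\kappa\log n}g,\quad h=\log\frac nd,\quad m=\#\{i\ge1:\lambda_i\le1/2\}.
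\]
Thus $a_i=\eta/\lambda_i$. Since $\sum_i(1-\lambda_i)^2=n/d$, we have $m\le4n/d$. Moreover
\begin{equation}\label{e:Astar}
A_*=\sum_{i\ge2}a_i(1-\lambda_i)^2,\qquad
\sum_{i\ge2}\big|a_i1_{i\le m}-a_i(1-\lambda_i)^2\big|\le2\eta\Big(m+\frac nd\Big)\lesssim\frac{\log n}d .
\end{equation}

\subsection{A heat kernel bound in terms of the relaxation time}
We use the following result on the volume $V(r)$ of balls.

\begin{thm}[Tessera and Tointon \cite{TT24}]\label{T:TT}
There are absolute constants $\eps_0,r_0,C_0>0$ with the following property. If a finite connected vertex-transitive graph satisfies $V(r)\le\eps_0r^3V(1)$ for some integer $r\ge r_0$, then $V(r')\le C_0(r'/r)^2V(r)$ for all integers $r'\ge r$.
\end{thm}

This is the two-dimensional case of their description of the further growth of a ball of polynomial volume in a group; see also \cite{TT21,TT20}. One applies it to the set $S$ of automorphisms moving $o$ by at most one step, for which $|S^r|/|S|=V(r)/V(1)$.

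\begin{prop}\label{P:HK}
For every $\Gamma$ and every $t\ge d$,
\[
p(t)\lesssim\frac{d^{1/4}}{t^{5/4}}+\frac{\trel}{nt}+\frac1n .
\]
\end{prop}

\begin{proof}
Let $T$ maximise $u^{5/4}p(u)$ over $[d,t]$. Multiplied by $t^{5/4}$, the right-hand side is increasing in $t$, so it suffices to prove the bound at $T$. Let $R$ be a large absolute constant. If $T\le R^4d$, the bound follows from $p(d)\le2/d$. Assume therefore that $T>R^4d$.

\emph{Step 1: choice of a scale.} Let $s$ maximise $u^2p(u)$ over $[d,T/R]$. Then
\begin{equation}\label{e:scale}
p(s)\le(T/s)^{5/4}p(T),\qquad p(u)\le(s/u)^2p(s)\quad\text{for }d\le u\le s .
\end{equation}
Also $s^2p(s)\ge(T/R)^2p(T)$. Hence $R\le T/s\le R^{8/3}$, and $s\ge Rd$.

For $w\in\{s,T\}$ consider the invariant pseudometric
\[
\dd_w(x,y)=\frac{\|p_{w/2}(x,\cdot)-p_{w/2}(y,\cdot)\|_2}{\sqrt{p(w)}},\qquad\dd_w(x,y)^2=2\Big(1-\frac{p_w(x,y)}{p(w)}\Big).
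\]
In both cases $p(w/2)\le4p(w)$, so log-convexity gives $p(w+u)\ge(1-3u/w)p(w)$. Therefore
\begin{equation}\label{e:disp}
\E\,\dd_w(X_0,X_u)^2\le6u/w\qquad(u\ge0).
\end{equation}
Letting $u\to0$, we find that every edge $xy$ of $\Gamma$ has $\dd_s(x,y)^2\le6d/s\le1/4$.

Let $\Gamma'$ be the graph on the same vertices in which distinct $x,y$ are adjacent when $\dd_s(x,y)\le1$. It is vertex-transitive and contains $\Gamma$. Denote its distance, diameter and volume function by $\operatorname{dist}'$, $D'$ and $V$.

\emph{Step 2: volumes in $\Gamma'$.} By \eqref{e:disp}, $X_{s/12}$ lies within $\Gamma'$-distance one of $X_0$ with probability at least $1/2$. Hence $V(1)\ge1/(2p(s/12))\gtrsim1/p(s)$.

If $x,y$ are adjacent in $\Gamma'$, then $p_s(x,y)\ge p(s)/2$. Averaging the triangle inequality over the midpoint of a bridge and using \eqref{e:disp},
\[
\dd_T(x,y)^2\le2\sum_z\frac{p_{s/2}(x,z)p_{s/2}(z,y)}{p_s(x,y)}\big(\dd_T(x,z)^2+\dd_T(z,y)^2\big)\le\frac{96s}T .
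\]
Let $r=\lfloor\sqrt{T/(96s)}\rfloor$. On the $\Gamma'$-ball of radius $r$ around $o$ we have $p_T(o,\cdot)\ge p(T)/2$. With \eqref{e:scale}, this gives
\[
V(r)\le2/p(T),\qquad V(r)\lesssim r^{5/2}V(1).
\]
For $R$ large, Theorem \ref{T:TT} applies at radius $r$. Its conclusion shows that its hypothesis also holds at every larger radius. If $D'\le8r$ we get $n\lesssim V(r)\le2/p(T)$, and we are done. Otherwise we get
\begin{equation}\label{e:vol}
n\lesssim(D'/r)^2V(r)\lesssim\frac{sD'^2}{Tp(T)},\qquad V(\lfloor D'/4\rfloor)\gtrsim n .
\end{equation}

\emph{Step 3: the relaxation time.} Let $\sigma$ be the first time at which $\dd_s(X_0,X_\cdot)>1/2$. Edges of $\Gamma$ have $\dd_s$-length at most $1/2$, so $X_\sigma$ is adjacent to $X_0$ in $\Gamma'$. For $u\le s/400$, \eqref{e:disp} gives $\P(\dd_s(X_0,X_u)>1/4)\le1/4$. By the strong Markov property,
\[
\tfrac34\,\P(\sigma\le s/400)\le\P\big(\dd_s(X_0,X_{s/400})>1/4\big)\le\tfrac14 .
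\]
Successive copies of $\sigma$ are i.i.d.\ by transitivity. The number of them completed by time $s$ therefore has an exponential tail, and $\E\operatorname{dist}'(X_0,X_s)^2\lesssim1$.

By the second part of \eqref{e:vol}, $f=\operatorname{dist}'(o,\cdot)$ has $\operatorname{Var}_\pi f\gtrsim D'^2$. On the other hand
\[
(1-e^{-s\lambda_2})\operatorname{Var}_\pi f\le\tfrac12\E_\pi\big(f(X_0)-f(X_s)\big)^2\lesssim1 .
\]
As $D'>8r$ is large, it follows that $sD'^2\lesssim\trel$. The first part of \eqref{e:vol} now yields $p(T)\lesssim\trel/(nT)$.
\end{proof}

\begin{corollary}\label{C:tail}
For every $\Gamma$ we have $\thit\lesssim n+\trel\log n$ and, for $t\ge d$,
\begin{equation}\label{e:tail}
\int_t^\infty\Big(p(u)-\frac1n\Big)du\lesssim\Big(\frac dt\Big)^{1/4}+\frac{\trel}n\Big(1+\log_+\frac{\trel}t\Big).
\end{equation}
\end{corollary}

\begin{proof}
Integrate Proposition \ref{P:HK} up to $t'=\max(t,\trel)$. The remaining integral is at most $\trel(p(t')-1/n)$, and a second use of the proposition gives \eqref{e:tail}. For the bound on $\thit\le2ng$, take $t=d$ and use $\int_0^dp\le2$ and the crude bound $\trel\le\thit\le n^3$.
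\end{proof}

\subsection{Hitting times and fast regeneration}
For $\emptyset\ne H\subsetneq\Gamma$, let $T_H$ be the hitting time of $H$, and let $\theta_H$ be the least eigenvalue of the restriction of $\Delta$ to $\Gamma\setminus H$. The Aldous--Brown inequality \cite{AB92} (see \cite{BHT26} when $\Gamma\setminus H$ is disconnected) and its integral read
\begin{equation}\label{e:AB}
(1-\theta_H\trel)e^{-\theta_Ht}\le\P_\pi(T_H>t)\le e^{-\theta_Ht},\qquad0\le\theta_H^{-1}-\E_\pi T_H\le\trel .
\end{equation}
The function $f(y)=\E_yT_H$ satisfies $\Delta f=1-n\nu$ for a probability measure $\nu$ on $H$. So $f=\E_\pi T_H-nG\nu$. Averaging this over $H$, where $f$ vanishes, gives
\begin{equation}\label{e:cap}
\E_\pi T_H=\frac{\tav}{|H|}\sum_{x,y\in H}\nu(x)\rho(x,y).
\end{equation}
In particular $\E_\pi T_{\{x,y\}}=\tav(1+\rho(x,y))/2$.

Most of the paper takes place under the condition
\begin{equation}\label{M}\tag{M}
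\treg\log n=o(\tav).
\end{equation}
By \eqref{e:basic} and Corollary \ref{C:tail}, it implies that $g\asymp1$, that $\treg\log n=o(n)$, and that $a_2\to0$. It also allows us to replace $\thit$ by $\tav$ in \eqref{G}, and turns condition (ii) of Theorem \ref{T:explicit} into
\begin{equation}\label{e:ii}
(h-A_*)/\sqrt h\longrightarrow+\infty .
\end{equation}

\begin{prop}\label{P:M}
\eqref{G} implies \eqref{M}.
\end{prop}

The proof follows the union bound strategy of \cite[Section 5.2]{BHT22}, with a spectral argument replacing the geometric estimates. The use of test functions on a spectral embedding is in the spirit of \cite{LM08}.

\begin{proof}
Suppose that $\eta\treg\ge\eps>0$ along a subsequence, and let $\theta=\theta_{\{o\}}$. We claim that
\begin{equation}\label{e:gain}
\thit-1/\theta\gtrsim\treg .
\end{equation}
Since $1/\theta\le2\tav$, this gives $\theta\thit\ge1+c\eps/\log n$. Then for $s\ge0$,
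\[
\P(\taucov>\thit(\log n+s))\le ne^{-\theta\thit(\log n+s)}\le e^{-c\eps}e^{-s},
\]
which contradicts \eqref{G} when $s$ is large.

If $\trel\le\treg/2$, then \eqref{e:gain} follows from \eqref{e:AB}. So assume that $\trel>\treg/2$, and in particular that $\trel\to\infty$. The eigenvalues in $(0,\lambda_2)$ of the restriction of $\Delta$ to $\Gamma\setminus\{o\}$ are the zeros of
\[
z\mapsto(\Delta-z)^{-1}(o,o)=\frac1n\sum_{i\ge1}\frac1{\lambda_i-z}.
\]
There is exactly one zero in this interval, so it is $\theta$. Hence the positive weights $\omega_i=\theta/(\lambda_i-\theta)$, $i\ge2$, sum to one, and
\[
\frac1\theta-\tav=\sum_{i\ge2}\frac{\omega_i}{\lambda_i}\le\trel\Big(1-\frac{\theta\Sigma}2\Big),\qquad\text{where }\Sigma=\sum_{\lambda_i>2\lambda_2}\frac1{\lambda_i}.
\]
As $\trel\le\treg$, it suffices to prove that $\Sigma\gtrsim\tav$.

Let $k$ be the number of eigenvalues in $(0,2\lambda_2]$. Proposition \ref{P:HK}, or $p(t)\le e^{-t}+1/d$ if $\trel<d$, gives $k\le e^2np(\trel)\lesssim1+n/\trel$. Thus $\Sigma\gtrsim n$ and $\tav\le\Sigma+C(n+\trel)$. It remains to show that $\Sigma\gtrsim\trel$ when $\trel\ge C_1n$, for an absolute constant $C_1\ge1$ of our choice. In that case $k\le k_0$, with $k_0$ absolute and independent of $C_1$.

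The map $\Phi=\sqrt{n/k}\,(\varphi_2,\dots,\varphi_{k+1})$ takes values in the unit sphere of $\mathbb R^k$ and has mean zero. Automorphisms of $\Gamma$ act on its image by isometries, and
\[
\frac1d\sum_{y\sim x}|\Phi(x)-\Phi(y)|^2\le4\lambda_2 .
\]
Put $\delta=1/(6k_0+12)$ and $C_1=4/\delta^2$. Then every edge is mapped to a segment of length at most $\delta$. Along a path from $o$ to a vertex $y$ with $|\Phi(y)-\Phi(o)|\ge1$, we can therefore find $k+2$ vertices $z_j$ whose images are at mutual distance at least $5\delta$.

The functions $f_j=(2\delta-|\Phi-\Phi(z_j)|)_+$ have disjoint supports with no edges between them, and $\langle f_j,\Delta f_j\rangle\le2\lambda_2n$. Moreover $\|f_j\|_2^2\gtrsim n$, because the sphere is covered by boundedly many sets of diameter $\delta$, and all $\delta$-balls centred on the image of $\Phi$ have preimages of the same size. By the min-max principle, $\lambda_{k+2}\lesssim\lambda_2$. Hence $\Sigma\ge1/\lambda_{k+2}\gtrsim\trel$.
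\end{proof}

\subsection{The spectral condition}
We realise $S_k=A_k+\sqrt2B(A_k)$ with $B$ a Brownian motion, and put $S_1=0$. Let
\[
F(k)=\tfrac14(\log k)^{1/3},\qquad\cV_j=\{S_k>\log k+jF(k)\text{ for some }2\le k\le m\},\quad j=-1,0,1 .
\]
Note that $\log k-F(k)$ is positive and increasing for $k\ge2$.

\begin{lemma}\label{L:robust}
Assume that $a_2\to0$.
\begin{enumerate}
\item[(a)] With probability tending to one, $S_k\le\log k-F(k)$ for all $k\ge2$ such that $A_k\le\frac14\log k$.
\item[(b)] If $\P(\cV_1)\to0$, then $\P(\cV_{-1})\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $k$ we have $S_k\to0$ in probability. For the indices in (a) we also have $S_k\le\frac12\log k+\sup_t(\sqrt2B(t)-t)$, and the supremum is finite. This proves (a).

For (b), let $f(t)=\min(t,t^{1/3})$. As $f'$ is square integrable, the Cameron--Martin theorem shows that the law of $B+\sqrt2f$ is absolutely continuous with respect to that of $B$. So with probability tending to one, $S_k+2f(A_k)\le\log k+F(k)$ for all $2\le k\le m$. The indices not covered by (a) tend to infinity uniformly, since $A_k\le ka_2$, and they satisfy $f(A_k)\ge F(k)$.
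\end{proof}

\begin{lemma}\label{L:SC}
\begin{enumerate}
\item[(a)] \eqref{SC} implies \eqref{M}.
\item[(b)] If \eqref{M} holds and $d\ge\log^{10}n$, then \eqref{SC} is equivalent to $\P(\cV_0)\to0$.
\item[(c)] If $h/(\log\log n)^2\to\infty$, then \eqref{M} is equivalent to (i), and under \eqref{M}, \eqref{SC} is equivalent to \eqref{e:ii}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The constraint at $k=2$ gives $a_2\to0$. Since $\P(S_k>A_k)=1/2$, we also have $A_k\le\log k$ for all $k\le n/2$. By monotonicity, $a_i\lesssim(\log i)/i$ for all $i\ge2$. For $u=\eps/\eta$, dominated convergence gives $np(u)-1=\sum_{i\ge2}e^{-\eps/a_i}\to0$. By \eqref{e:treg}, $\eta\treg\le\eps+o(1)$.

(b) As $m\le n/2$, \eqref{SC} implies $\P(\cV_0)\to0$. For the converse, $a_i\ge\eta/2$ gives $A_k\le(1-1/(4g))\log n$ for $k\le n/2$. So under \eqref{M} alone,
\begin{equation}\label{e:top}
\P\big(S_k\le\log k\text{ for all }n/\log^{16}n\le k\le n/2\big)\to1 .
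\end{equation}
For $m<k\le n/\log^{16}n$ we have $A_k-A_m\le2\eta k=o(1)$, so $S_k=S_m+o_\P(1)$ uniformly. By Lemma \ref{L:robust}(b), either $m=1$, or $S_m\le\log m-F(m)$ with probability tending to one. In both cases these indices satisfy the constraint as well.

(c) We have seen that \eqref{M} implies (i). Conversely, \eqref{e:treg} and Proposition \ref{P:HK} with $u=\trel+d^{1/5}n^{4/5}$ give $\treg\lesssim u$, so (i) implies \eqref{M}.

Now assume \eqref{M}, and let $2\le k\le k_*:=n/(d\log^6n)$. Since $k\le enp(1/\lambda_k)$, Proposition \ref{P:HK} gives $1/\lambda_k\lesssim d+d^{1/5}(n/k)^{4/5}+\trel/k$. Thus, uniformly in this range,
\[
ka_k\lesssim\frac{(kd+\trel)\log n}n+\Big(\frac{kd}n\Big)^{1/5}\log n=o(1).
\]
So $A_k\le\frac14\log k$, and Lemma \ref{L:robust}(a) takes care of these indices. If $d\le\log^{10}n$, then \eqref{SC} follows from \eqref{e:top}, and \eqref{e:ii} holds because $g\asymp1$. By passing to subsequences we may therefore assume that $d\ge\log^{10}n$.

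By \eqref{e:Astar}, $A_m=A_*+o(1)$. For $k_*\le k\le m$ we have, uniformly,
\[
S_k\le A_*+O_\P(1+\sqrt{A_*}),\qquad\log k\ge h-6\log\log n .
\]
So \eqref{e:ii} implies $\P(\cV_0)\to0$. If \eqref{e:ii} fails, then $A_m\ge h-O(\sqrt h)$ along a subsequence. As $\log m\le h+\log4$, the probability $\P(S_m>\log m)$ does not tend to zero.
\end{proof}

\section{Decomposition into independent blocks}\label{S:blocks}

In this section and the next two, \eqref{M} is assumed, except in the proofs of the main theorems.

\subsection{Reduction to an earlier time}
Fix $K\ge0$, and set
\[
N=\lceil\log n\rceil,\qquad L=\tav(\log n-K)/N\asymp n .
\]
A \emph{block} is a stationary walk of duration $L$. Let $I_x$ be the indicator that it makes no jump into $x$. We take $N$ independent blocks, distinguished by superscripts, and define
\[
U=\{x:I_x^1\cdots I_x^N=1\},\qquad Z=|U| .
\]
For $|H|\le2$, \eqref{e:AB} and \eqref{e:cap} give $\E\prod_{x\in H}I_x=e^{-L/\E_\pi T_H}+o(1/\log n)$. Hence, uniformly in $x\ne y$,
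\begin{equation}\label{e:two}
\P(x\in U)=(1+o(1))\frac{e^K}n,\qquad\P(x,y\in U)=(1+o(1))\Big(\frac{e^K}n\Big)^{2/(1+\rho(x,y))}.
\end{equation}

\begin{lemma}\label{L:crit}
\begin{enumerate}
\item[(a)] Suppose that for every $K$ we have $\limsup\E|Z-e^K|\le Ce^{K/2}$, and that $\max_{x\ne y\in U}\rho(x,y)_+\to0$ in probability. Then \eqref{G} and the Poisson limit of Theorem \ref{T:main} hold.
\item[(b)] Suppose that there are $K$ and $\eps>0$ such that $\limsup\E\min(Z,z)\le(1-\eps)e^K$ for every fixed $z$. Then \eqref{G} fails.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s>-K$, add an independent $(N+1)$-th block of duration $(K+s)\tav$. Let $U_s$ be the set of vertices of $U$ that it does not visit. We first compare $U_s$ with the uncovered set $\mathcal U_s$ of $X$ at time $\tav(\log n+s)$.

By a theorem of Lov\'asz and Winkler \cite{LW98}, for each starting vertex $x$ there is a randomised stopping time at which the walk has law $\pi$, and whose mean is $\max_y(\E_xT_y-\E_\pi T_y)=\treg$. Their rule is for the jump chain, and we stop at the corresponding jump time, which has the same mean. Applying it before each block, we embed the $N+1$ independent blocks in $X$. They are separated by gaps of total expected duration $(N+1)\treg=o(n)$.

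The range of a gap, endpoints included, has expected size at most $1+\treg$. A gap is independent of the family of all blocks not adjacent to it. By \eqref{e:two} and $\E I_x\asymp1$, the expected number of vertices of $U$ visited during a gap is therefore $O(N(1+\treg)/n)=o(1)$. So for every $\delta>0$, with probability tending to one,
\begin{equation}\label{e:sandwich}
\mathcal U_{s+\delta}\subset U_s\subset\mathcal U_s .
\end{equation}

(a) If $H$ has bounded size and $\rho=o(1)$ between its distinct points, then \eqref{e:AB} and \eqref{e:cap} show that the last block avoids $H$ with probability $e^{-|H|(K+s)}+o(1)$. Apply this to all subsets of $U$, whose size is tight. We find that the law of $|U_s|$ is within $o(1)$ of the mixture $\operatorname{Bin}(Z,e^{-K-s})$. The total variation distance between this mixture and the Poisson law with mean $e^{-s}$ is at most $e^{-K-s}(1+\E|Z-e^K|)$. Use \eqref{e:sandwich}, and let $n\to\infty$, $K\to\infty$ and $\delta\to0$ in turn.

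(b) A union bound over $U$ gives
\[
\P(U_s\ne\emptyset)\le\E\min(1,e^{-K-s}Z)+o(1)\le(1-\eps)e^{-s}+o(1).
\]
With \eqref{e:sandwich}, this contradicts \eqref{G} for $s$ large and $\delta$ small.
\end{proof}

\subsection{Hard and soft killing}
The compensator of the number of jumps into $x$ during a block is
\[
\ell_x=\int_0^LP(X_t,x)\,dt,\qquad\text{and we set}\quad\zeta_x=e^{-\ell_x}.
\]
When the degree is large, $\zeta_x$ is a good substitute for $I_x$.

\begin{lemma}\label{L:soft}
Assume that $d\ge\log^{10}n$, and let $q(\beta)=\beta/(1+\beta\kappa)$. Uniformly in $x\ne y$, $\gamma\in[-1,1]$, $\Xi\in\{1,I_y,\zeta_y\}$ and $\beta\in[0,2]$,
\begin{align}
\E[I_x\zeta_x^\gamma\,\Xi]&=\E[\zeta_x^{1+\gamma}\,\Xi]+O(\log^{-9/2}n),\label{e:swap}\\
\E[\zeta_x^\beta]&=e^{-q(\beta)L/n}+o(1/\log n).\label{e:laplace}
\end{align}
\end{lemma}

\begin{proof}
Let $v=P(\cdot,x)$, a probability vector with $\|v\|_2=d^{-1/2}$. We write $I_x(t),\zeta_x(t),\Xi(t)$ for the same functionals over the interval $[0,t]$.

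The process $I_x(t)/\zeta_x(t)$ is a martingale of mean one. So $f_t(w)=\E_w[I_x(t)\zeta_x(t)^\gamma\Xi(t)]$ lies in $[0,1]$. It solves
\[
\partial_tf=-\Delta f-vf(x)-\gamma vf-Jf,
\]
where $Jf$ is $0$, $P(\cdot,y)f(y)$ or $P(\cdot,y)f$ according to the choice of $\Xi$. The last three terms have total $\ell^2$ norm at most $3d^{-1/2}$. By Duhamel's formula, for $t\le L$,
\[
|f_t(w)-f_t(x)|\le3d^{-1/2}\int_0^L\|p_u(w,\cdot)-p_u(x,\cdot)\|_2\,du .
\]
The $v$-average of the squared integrand is $e(u)=\frac2n\sum_i\lambda_ie^{-2u\lambda_i}$, and $\int_0^\infty(1+u)e(u)\,du\le1+g/2$. By Cauchy--Schwarz,
\[
\sum_wv(w)|f_t(w)-f_t(x)|\lesssim\sqrt{(\log n)/d}.
\]
Let $\nu_t(w)=\E_\pi[\zeta_x(t)^{1+\gamma}\Xi(t);X_t=w]\le1/n$. Then
\[
\frac d{dt}\langle\nu_t,f_{L-t}\rangle=\sum_w\nu_t(w)v(w)\big(f_{L-t}(x)-f_{L-t}(w)\big).
\]
Integrating over $[0,L]$ gives \eqref{e:swap}.

For \eqref{e:laplace}, let $\psi=Gv$. Then $\Delta\psi=v-1/n$, $\langle v,\psi\rangle=\kappa$ and $\|\psi\|_1\le2\treg$. Also
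\[
\sum_wv(w)(\psi(w)-\psi(x))^2\le\frac1d\sum_wv(w)\|G(w,\cdot)-G(x,\cdot)\|_2^2=\frac{2g}d ,
\]
so $\langle v,|\psi-\kappa|\rangle\lesssim d^{-1/2}$. With $q=q(\beta)$ and $f=1-q\psi$, one computes
\[
(\Delta+\beta v)f=q/n+\beta q\,v(\kappa-\psi).
\]
Let now $\nu_t(w)=\E_\pi[\zeta_x(t)^\beta;X_t=w]\le1/n$, with total mass $r(t)$. Then
\[
\langle\nu_t,f\rangle=r(t)+O(\treg/n),\qquad\frac d{dt}\langle\nu_t,f\rangle=-\frac qn\,r(t)+O\Big(\frac1{n\sqrt d}\Big).
\]
Hence $r(t)=1-\frac qn\int_0^tr+o(1/\log n)$ uniformly on $[0,L]$, and Gr\"onwall's lemma concludes the proof.
\end{proof}

For $d\ge\log^{10}n$, define
\[
\Lambda_x=\sum_{j=1}^N\ell_x^j,\qquad W=\sum_xe^{-\Lambda_x},\qquad\P^x=\P(\,\cdot\mid x\in U).
\]
Lemma \ref{L:soft} gives $\E W=e^K+o(1)$. Under $\P^x$ the blocks remain independent, so the same lemma and a Taylor expansion of $q$ at $1$ give, uniformly in $|\gamma|\le1$,
\begin{equation}\label{e:palm}
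\log\E^xe^{-\gamma\Lambda_x}=-\frac{NL}n\big(q(1+\gamma)-q(1)\big)+o(1)=-\gamma\mu+\frac{\gamma^2\sigma^2}2+O(|\gamma|^3\sigma^2)+o(1).
\end{equation}
Here
\[
\mu=\frac{NL}{n(1+\kappa)^2}=\log d+h-A_*+O(1),\qquad\sigma^2=\frac{2\kappa NL}{n(1+\kappa)^3}\asymp A_* .
\]

\section{Graphs which are not too dense}\label{S:sparse}

\subsection{When the degree condition fails}

\begin{prop}\label{P:fail}
Suppose that $d\ge\log^{10}n$, that $A_*\to\infty$, and that $(h-A_*)/\sqrt{A_*}$ is bounded above. Then \eqref{G} fails.
\end{prop}

\begin{proof}
Take $K=0$. By \eqref{e:palm}, $(\Lambda_x-\mu)/\sigma$ is asymptotically standard Gaussian under $\P^x$. So there is $\eps>0$ such that
\[
\P^x\big(\Lambda_x\le\log d-\sqrt{A_*}\big)\ge2\eps .
\]
Let $\bar\ell_x$ and $\bar\Lambda_x$ be the averages of $\ell_y$ and $\Lambda_y$ over the neighbours $y$ of $x$. With $v=P(\cdot,x)$, we have $\ell_x-\bar\ell_x=\int_0^L\Delta v(X_t)\,dt$. This variable is centred, and its variance is at most
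\[
\frac{2L}n\langle\Delta v,G\Delta v\rangle=\frac{2L}n\langle v,\Delta v\rangle\lesssim\frac1d .
\]
Since $\E I_x\asymp1$, it follows that $\E^x|\Lambda_x-\bar\Lambda_x|\lesssim Nd^{-1/2}\to0$.

By Jensen's inequality, $W\ge de^{-\bar\Lambda_x}$. The event $\mathcal E=\{W\ge e^{\sqrt{A_*}-1}\}$ therefore has $\P^x(\mathcal E)\ge\eps$ for every $x$, while $\P(\mathcal E)\to0$ by Markov's inequality. Hence
\[
\E\min(Z,z)\le z\P(\mathcal E)+\E[Z;\mathcal E^c]\le1-\eps+o(1),
\]
and Lemma \ref{L:crit}(b) applies.
\end{proof}

\subsection{A truncated second moment}
Let $t_0=d\log^8n$, and call $y$ \emph{near} $x$ if it belongs to
\[
\cN(x)=\Big\{y:\int_0^{t_0}p_u(x,y)\,du\ge\log^{-2}n\Big\}.
\]
Clearly $|\cN(x)|\le d\log^{10}n$. Write $\Theta(x,y)=2\rho(x,y)\log n$.

\begin{lemma}\label{L:far}
For every $\eps>0$,
\[
\frac1n\sum_{y\notin\cN(x)}e^{\Theta(x,y)}1_{\Theta(x,y)\ge\eps}\longrightarrow0 .
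\]
\end{lemma}

\begin{proof}
Let $\delta=\trel\log n/n\to0$. For $b\ge\eps$ put $t=\max(t_0,\trel e^{-3b})$. By \eqref{e:tail}, for $n$ large and uniformly in $b$,
\[
\Theta(x,y)-\frac{2\log n}g\int_0^tp_u(x,y)\,du\le C\Big(\frac1{\log n}+\delta(1+3b)\Big)\le\frac b2 .
\]
So $\Theta(x,y)\ge b$ forces $\int_0^tp_u(x,y)\,du\ge c\eps/\log n$. If $t=t_0$, this is impossible for $y\notin\cN(x)$. Otherwise it holds for at most $Ct(\log n)/\eps=C\delta ne^{-3b}/\eps$ vertices. Sum over $b=\eps,\eps+1,\dots$
\end{proof}

\begin{prop}\label{P:hold}
If $h/(\log\log n)^2\to\infty$ and \eqref{e:ii} holds, then \eqref{G} and the Poisson limit hold.
\end{prop}

\begin{proof}
We may treat the cases $d\le\log^{10}n$ and $d\ge\log^{10}n$ separately. In the first, declare every vertex \emph{good}. By \eqref{e:basic}, $\rho\le1-c$ off the diagonal. By \eqref{e:two}, the expected number of near pairs of distinct vertices in $U$ is then $O(n^{1-2/(2-c)}\log^{20}n)=o(1)$.

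In the second case, call $x$ \emph{good} if $\Lambda_x\ge b:=\log d+11\log\log n$. By \eqref{e:ii} we have $A_*\le h$ and $(\mu-b)/\sqrt h\to\infty$. Chernoff's bound and \eqref{e:palm} with $\gamma=h^{-1/2}$ give $\P^x(\Lambda_x<b)\to0$. Furthermore, \eqref{e:swap} with $\gamma=-1$ gives, for $x\ne y$,
\[
\P(x,y\in U,\ \Lambda_x\ge b)\le e^{-b}\,\E[I_x\zeta_x^{-1}I_y]^N=(1+o(1))\,e^{-b}\,\frac{e^K}n .
\]
So the expected number of near pairs of distinct good vertices in $U$ is $O(de^{-b}\log^{10}n)=o(1)$.

In both cases, the number $Z'$ of good vertices in $U$ satisfies $\E(Z-Z')\to0$. For pairs which are not near, \eqref{e:two} gives
\[
\P(x,y\in U)\le(1+o(1))\,e^{2K}n^{-2}e^{\Theta(x,y)_+}.
\]
By Lemma \ref{L:far}, $\E Z'(Z'-1)\le e^{2K}+o(1)$. Hence $\operatorname{Var}Z'\le e^K+o(1)$ and $\E|Z-e^K|\le e^{K/2}+o(1)$. The same bounds show that, with probability tending to one, no two distinct vertices of $U$ have $\Theta\ge1$. Lemma \ref{L:crit}(a) applies.
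\end{proof}

\begin{proof}[Proof of Theorem \ref{T:explicit}]
By Proposition \ref{P:M} and Lemma \ref{L:SC}(c), each of \eqref{G} and (i) implies \eqref{M}, and \eqref{M} implies (i). So assume \eqref{M}, under which (ii) is \eqref{e:ii}. If it holds, apply Proposition \ref{P:hold}. If it fails, then along a subsequence $A_*\ge h-O(\sqrt h)$. This forces $A_*\to\infty$ and, since $g\asymp1$, also $d\ge n^c$. Apply Proposition \ref{P:fail}.
\end{proof}

\section{Dense graphs}\label{S:dense}

Until the proof of Theorem \ref{T:main} we assume, in addition to \eqref{M}, that
\begin{equation}\label{e:dense}
h\le(\log\log n)^3,\qquad A_*\le(\log\log n)^4 .
\end{equation}
Then $d=n^{1-o(1)}$, and
\[
\kappa':=\kappa+2/d\lesssim(\log\log n)^4/\log n .
\]
By \eqref{e:PGP}, $G(x,y)\le\kappa'$ for $x\ne y$. The separation hypothesis of Lemma \ref{L:crit}(a) is therefore automatic, and only $Z$ has to be studied.

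\subsection{A Gaussian partition function}
For $2\le i\le m$, let $\Pi_i$ be the projection on the whole eigenspace of $\lambda_i$. Let $\psi_i$ be independent centred Gaussian fields on $\Gamma$ with covariance $2a_in\Pi_i/\operatorname{rank}\Pi_i$. Each $\psi_i$ lies in its eigenspace and has variance $2a_i$ at every vertex. Define
\[
\phi^k=\sum_{i=2}^k\psi_i,\qquad M_k=\frac1n\sum_xe^{\phi^k(x)-A_k},\qquad M=M_m .
\]
The sequence $(M_k)$ is a martingale with mean one. Let $\Q_x$ be the law with density $e^{\phi^m(x)-A_m}$. Under $\Q_x$, the variables $\psi_i(x)$ are independent with mean and variance $2a_i$. So $(\phi^k(x)-A_k)_k$ has the law of $(S_k)_k$.

\begin{prop}\label{P:gauss}
\begin{enumerate}
\item[(a)] If $\P(\cV_0)\to0$, then $M\to1$ in probability.
\item[(b)] If $\liminf\P(\cV_1)>0$, there is $\eps>0$ such that $\limsup\E\min(M,z)\le1-\eps$ for every fixed $z$.
\end{enumerate}
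\end{prop}

\begin{proof}
(a) The hypothesis gives $A_k\le\log k$ for $k\le m$, hence $a_i\le(\log i)/(i-1)$ for $i\le m$. Let $\mathcal G_x$ be the event that $\phi^k(x)-A_k\le\log k-F(k)$ for all $2\le k\le m$, and let
\[
M'=\frac1n\sum_xe^{\phi^m(x)-A_m}1_{\mathcal G_x}\le M .
\]
By Lemma \ref{L:robust}(b), $\E M'=1-\P(\cV_{-1})\to1$. It suffices to show that $\limsup\E M'^2\le1$.

For $j\ge1$ put $k_j=\#\{i\ge1:\lambda_i\le2^{-j}\}$ and $\alpha_j=2^j\eta$. Let $\Theta_j$ be the covariance of $\phi^m-\phi^{k_j}$. Thus $\Theta_1=0$, and $\Theta_j$ is the covariance of $\phi^m$ for $j$ large. Fix $\eps>0$. Pairs $(x,y)$ at which this last covariance is at most $\eps$ contribute at most $e^\eps$ to $\E M'^2$.

For any other pair there is a $j$ with $\Theta_j(x,y)\le\eps<\Theta_{j+1}(x,y)$. Then $k_j\ge2$ and $\alpha_j\le a_2=o(1)$. Using the constraint of $\mathcal G_x$ at $k_j$, and the independence of $\phi^{k_j}$ and $\phi^m-\phi^{k_j}$, we get
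\[
\E\big[e^{\phi^m(x)+\phi^m(y)-2A_m}1_{\mathcal G_x}\big]\le e^\eps k_je^{-F(k_j)} .
\]
Since $(k_j-1)\alpha_j\le A_{k_j}\le\log k_j$, we have $k_j\lesssim\alpha_j^{-1}\log(1/\alpha_j)$. As $ke^{-F(k)}$ is increasing,
\[
k_je^{-F(k_j)}\lesssim\alpha_j^{-1}\log(1/\alpha_j)\,e^{-F(1/\alpha_j)} .
\]
The proportion of pairs with $\Theta_{j+1}>\eps$ is at most
\[
\frac1{\eps^2n^2}\sum_{x,y}\Theta_{j+1}(x,y)^2=\frac4{\eps^2}\sum_{k_{j+1}<i\le m}a_i^2\le\frac4{\eps^2}\sum_{i\ge2}\min\Big(2\alpha_j,\frac{\log i}{i-1}\Big)^2\lesssim\frac{\alpha_j\log(1/\alpha_j)}{\eps^2}.
\]
Altogether,
\[
\E M'^2\le e^\eps+\frac{Ce^\eps}{\eps^2}\sum_{j:\,\alpha_j\le a_2}\log^2(1/\alpha_j)\,e^{-F(1/\alpha_j)} .
\]
The $\alpha_j$ form a geometric sequence and $a_2\to0$, so the sum tends to zero.

(b) Work under $\Q_x$, identifying $S_k$ with $\phi^k(x)-A_k$. Let $R=\max(1,\max_{2\le k\le m}A_k/\log k)$. For $2\le k\le m$, define $r$ by $2^{r-1}\le k<2^r$, and put $u=2^{-r}/\eta$ and $\nu=p_u(x,\cdot)$. Two applications of Jensen's inequality give
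\[
\log M_k\ge\langle\nu,\phi^k\rangle-A_k-\sum_y\nu(y)\log(n\nu(y))\ge S_k-Y_k-\log(np(2u)),
\]
where
\[
Y_k=\phi^k(x)-\langle\nu,\phi^k\rangle=\sum_{i=2}^k(1-e^{-u\lambda_i})\psi_i(x).
\]
The terms of $Y_k$ are independent Gaussians, each with mean and variance at most $2a_iu\lambda_i=2^{1-r}$. So for each $r$, the maximum of $Y_k$ over the corresponding indices exceeds $2+t$ with probability at most $e^{-t^2/4}$. Summing over $r$ shows that $Y_k\le(\log k)^{1/4}+O_\P(1)$ uniformly in $k$.

Next, $a_i\le R(\log i)/(i-1)$ for $i\le m$, and $u\ge1/(2\eta m)\gtrsim d/\log n$. Hence
\[
np(2u)\le1+\sum_{i\ge2}\exp\Big(-\frac{i-1}{kR\log i}\Big)+ne^{-u}\lesssim kR\log(kR).
\]
We have shown that, simultaneously for all $2\le k\le m$,
\begin{equation}\label{e:lower}
\log M_k\ge S_k-\log k-(\log k)^{1/4}-\log\big(R\log(kR)\big)-O_\P(1).
\end{equation}

Suppose first that $R\le4$. On $\cV_1$, take the first $k$ with $S_k>\log k+F(k)$. It tends to infinity in probability because $a_2\to0$, and so does the right-hand side of \eqref{e:lower}. If $R>4$, take instead $k$ with $A_k=R\log k$. Again $k\to\infty$, and $S_k\ge\frac12R\log k$ with probability tending to one, so the same conclusion holds.

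Thus there are $\eps>0$ and $z_n\to\infty$ such that $\mathcal E=\{\max_kM_k\ge z_n\}$ has $\Q_x(\mathcal E)\ge\eps$. By transitivity this holds for every $x$, so $\E[M;\mathcal E]\ge\eps$. Doob's inequality gives $\P(\mathcal E)\le1/z_n$. Therefore $\E\min(M,z)\le1-\eps+z/z_n$.
\end{proof}

\subsection{Comparison with the uncovered set}

\begin{lemma}\label{L:ZW}
For every $K$, $\limsup\E|Z-W|\le Ce^{K/2}$.
\end{lemma}

\begin{proof}
Replacing the blocks one at a time, we have
\[
Z-W=\sum_{j=1}^N\sum_xw_j(x)(I_x^j-\zeta_x^j),\qquad w_j(x)=\prod_{i<j}I_x^i\prod_{i>j}\zeta_x^i .
\]
By \eqref{e:swap}, $\E[(I_x-\zeta_x)(I_y-\zeta_y)]=O(\log^{-9/2}n)$ for $x\ne y$. Conditioning on the other blocks, the $j$-th term therefore has expected absolute value at most
\[
\E\|w_j\|_2+O(\log^{-9/4}n)\,\E\|w_j\|_1 .
\]
By Lemma \ref{L:soft}, $\E\|w_j\|_1\lesssim e^K$ and $\E\zeta_x^2\le(1-c)\E I_x$. The latter gives
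\[
\E\|w_j\|_2^2=n(\E I_x)^{j-1}(\E\zeta_x^2)^{N-j}\lesssim e^K(1-c)^{N-j}.
\]
Summing over $j$ proves the lemma.
\end{proof}

\begin{lemma}\label{L:WM}
For every $K$ and every bounded continuous $f$ on $[0,\infty)$, $\E f(e^{-K}W)-\E f(M)\to0$.
\end{lemma}

\begin{proof}
Write $Y_x=L/n-\ell_x$, a centred variable.

\emph{Step 1: exponential moments.} We use the Feynman--Kac bound, as in \cite{Wu00}. With $v=P(\cdot,x)$,
\[
\log\E e^{-\beta Y_x}\le L\sup_{\|\chi\|_2=1}\big(\beta\langle v-1/n,\chi^2\rangle-\langle\chi,\Delta\chi\rangle\big).
\]
Write $\chi=\bar\chi+\chi_0$ with $\bar\chi$ constant and $\chi_0$ of mean zero, and let $e=\langle\chi,\Delta\chi\rangle$. By \eqref{e:PGP}, $G\le2I+PGP$ as quadratic forms. Bounding a norm by a trace, we get $\|v^{1/2}Gv^{1/2}\|\le\kappa'$ and $\|G\|\le n\kappa'$, where $v^{1/2}$ acts by multiplication. So both $\langle v,\chi_0^2\rangle$ and $\|\chi_0\|_2^2/n$ are at most $\kappa'e$. As $|\bar\chi|\le n^{-1/2}$,
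\[
|\langle v-1/n,\chi^2\rangle|\le2\sqrt{\kappa'e/n}+\kappa'e .
\]
For $|\beta|\le1/(2\kappa')$ the supremum is thus at most $2\beta^2\kappa'/n$. Consequently
\begin{equation}\label{e:expmom}
\E\exp\big(|Y_x|/\sqrt{\kappa'}\big)\lesssim1 .
\end{equation}
A centred Gaussian field with the same covariance as $Y$ satisfies \eqref{e:expmom} as well.

\emph{Step 2: Lindeberg replacement.} For $\alpha>0$, let $\Psi(z)=\exp(-\alpha\sum_xe^{z_x})$. Let $\langle\cdot\rangle_z$ denote the average with weights proportional to $e^{z_x}$. The function $\Psi$ is obtained from $\log\sum_xe^{z_x}$ by composing with a function whose first three derivatives are bounded. Hence, for $0\le t\le1$,
\[
|\partial_t^3\Psi(z+tY)|\lesssim\langle|Y|^3\rangle_{z+tY}\le\langle|Y|^3e^{|Y|}\rangle_z\,\langle e^{|Y|}\rangle_z .
\]
For fixed $z$, the right-hand side has expectation $O(\kappa'^{3/2})$, by Cauchy--Schwarz and \eqref{e:expmom}.

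Now $W=\sum_x\exp(-NL/n+\sum_jY_x^j)$. Replace the fields $Y^j$ one at a time by independent Gaussian fields with the same covariance. In Taylor's formula the terms of order at most two have the same expectation. So $\E e^{-\alpha W}$ changes by $O(N\kappa'^{3/2})=o(1)$. Both sequences are tight, so $W$ has the same subsequential limits in law as
\[
W'=\sum_xe^{-NL/n+\phi'(x)},
\]
where $\phi'$ is centred Gaussian with covariance $N\operatorname{Cov}(Y)$.

\emph{Step 3: the covariance.} By the spectral theorem, $\phi'$ has covariance $2n\sum_{i\ge2}b_i\varphi_i(x)\varphi_i(y)$, where
\[
b_i=\frac{N(1-\lambda_i)^2}{n^2}\int_0^L(L-u)e^{-\lambda_iu}\,du=a_i(1-\lambda_i)^2\big(1+O(\kappa')+O(1/\log n)\big).
\]
By \eqref{e:Astar} and \eqref{e:dense}, $\sum_i|b_i-a_i1_{i\le m}|\to0$. Moreover
\[
\frac{NL}n-\sum_ib_i=\Big(g-\frac\kappa g\Big)\log n-gK+o(1)=\log n-K+o(1),
\]
because $g=1+\kappa-2/n$ and $\kappa^2\log n\to0$. Thus $e^{-K}W'=(1+o(1))\frac1n\sum_xe^{\phi'(x)-\sum_ib_i}$.

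Finally, $\phi^m$ has a covariance of the same form, with coefficients $a_i1_{i\le m}$. Each of $\phi'$ and $\phi^m$ is therefore the sum of the field with coefficients $\min(b_i,a_i1_{i\le m})$ and an independent field of variance $o(1)$. In this coupling, $\E|e^{-K}W'-M|\to0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:M} and Lemma \ref{L:SC}(a), each of \eqref{G} and \eqref{SC} implies \eqref{M}. So we may assume \eqref{M}, which gives $\thit\asymp n$. Passing to subsequences, it is enough to treat the following three cases.

If $h\ge(\log\log n)^3$, the result follows from Theorem \ref{T:explicit} and Lemma \ref{L:SC}(c). The Poisson limit is given by Proposition \ref{P:hold}.

If $h\le(\log\log n)^3$ and $A_*\ge(\log\log n)^4$, then \eqref{G} fails by Proposition \ref{P:fail}. So does \eqref{SC}, because $A_m=A_*+o(1)>\log m$.

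In the remaining case \eqref{e:dense} holds. Suppose that \eqref{SC} is true. By Proposition \ref{P:gauss}(a) and Lemma \ref{L:WM}, $W\to e^K$ in probability. As $\E W\to e^K$, the convergence also holds in $L^1$. Lemmas \ref{L:ZW} and \ref{L:crit}(a) now give \eqref{G} and the Poisson limit.

Suppose instead that \eqref{SC} is false. By Lemmas \ref{L:SC}(b) and \ref{L:robust}(b), $\P(\cV_1)$ is bounded away from zero along a subsequence. Along it, Proposition \ref{P:gauss}(b) and Lemmas \ref{L:ZW} and \ref{L:WM} give
\[
\limsup\E\min(Z,z)\le\big(1-\eps+Ce^{-K/2}\big)e^K\qquad\text{for all }K\text{ and }z,
\]
with $\eps>0$ independent of $K$. Taking $K$ large, Lemma \ref{L:crit}(b) shows that \eqref{G} fails.
\end{proof}

\end{document}
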